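\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\one}{\mathbf{1}}

\title[Minimal diffeomorphisms with Lebesgue spectrum]{Minimal diffeomorphisms of the two-torus with Lebesgue spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $C^\infty$ area-preserving diffeomorphisms of the two-torus which are minimal and mixing, and in fact have countable Lebesgue spectrum. They can be chosen to be uniquely ergodic, or else to be counterexamples to the Franks-Misiurewicz conjecture.
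\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a homeomorphism of $\T^2=\R^2/\Z^2$ homotopic to the identity, and let $F$ be a lift. Misiurewicz and Ziemian \cite{MZ} associated to $F$ a compact convex \emph{rotation set}, which can be written as
$$\rho(F)=\left\{\int (F-\mathrm{id})\,d\mu:\ \mu \text{ is an $f$-invariant probability}\right\}.$$
If $f$ has no periodic points, this set has empty interior \cite{Fr}. So either it is a point, and $f$ is called a \emph{pseudo-rotation}, or it is a segment. Two questions have guided the study of these maps: (i) which segments occur, and (ii) how much of the dynamics of a translation $f$ must retain.

\smallskip

Question (i) is the subject of the conjecture of Franks and Misiurewicz \cite{FM}, which predicts in particular that a non-degenerate rotation segment contains a rational point. For rational slopes this is true. It was proved for minimal maps by Kocsard \cite{Koc} and Koropecki, Passeggi and Sambarino \cite{KPS}, for maps with bounded deviations by Passeggi and Sambarino \cite{PS}, and recently in general by Liu \cite{Liu}. For irrational slopes it is false, as Avila discovered. Avila and Liu \cite{AL} give smooth minimal counterexamples, one of which preserves area and is weakly mixing.

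\smallskip

On the circle, question (ii) is answered by Poincar\'e's theorem: there is always an irrational rotation factor. Producing such a factor is also the key step in \cite{PS}. On the torus the factor may be missing, since there are smooth minimal weakly mixing maps (see \cite{FKa}), and since minimal maps which are not pseudo-rotations are topologically mixing \cite{Koc}. However, several results rule out mixing with respect to area. A smooth area-preserving flow on $\T^2$ without rest points is never mixing \cite{Ka67,Ko72}. Conservative pseudo-rotations with sufficiently Liouville rotation are rigid on the disc \cite{Br,AFLXZ}, and also on the torus under a bounded deviation hypothesis \cite{WZ}.

The smooth mixing examples of zero entropy known to us on surfaces come from flows with rest points. They were found by Kochergin \cite{Ko75}, and Fayad, Forni and Kanigowski \cite{FFK} showed that some of them have countable Lebesgue spectrum. In dimension three there are Fayad's minimal mixing flows \cite{Fa}, and a diffeomorphism with simple Lebesgue spectrum was recently obtained in \cite{OA}. To our knowledge, no smooth mixing area-preserving diffeomorphism of a closed surface without periodic points was known.

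\smallskip

Here we show that such diffeomorphisms exist, with either shape of rotation set. Their Koopman operator is unitarily equivalent to that of a hyperbolic toral automorphism. Thus, from the spectral point of view, the answer to (ii) is that nothing has to be retained.

\subsection{Precise result}

We write $\Leb$ for Lebesgue measure on $\T=\R/\Z$ or on $\T^2$, and $L^2_0$ for the functions of zero mean in $L^2(\T^2)$. An area-preserving map $f$ has \emph{countable Lebesgue spectrum} if $L^2_0$ has an orthonormal basis of the form $\{u_i\circ f^t: i\in\N,\ t\in\Z\}$. This implies that $f$ is mixing.

\begin{thm*}
Fix one of the following two properties:
\begin{itemize}
\item[(A)] $f$ is uniquely ergodic, and hence a pseudo-rotation;
\item[(B)] $\rho(F)$ is a non-degenerate segment without rational points.
\end{itemize}
Every $C^\infty$ neighborhood of a translation of $\T^2$ contains an area-preserving $C^\infty$ diffeomorphism $f$ which has this property, is minimal, and has countable Lebesgue spectrum.
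\end{thm*}

These maps have zero topological entropy by \cite{Ka80}, and in case (B) the slope is irrational by the results quoted above. They also have unbounded deviations in every rational direction. Indeed, if $\langle F^n(z)-z,k\rangle-nr$ were bounded for some $k\in\Z^2\setminus\{0\}$ and $r\in\R$, the Gottschalk-Hedlund theorem would give a non-constant continuous eigenfunction.

We do not prescribe the rotation set, and the examples are not claimed to be analytic. The construction uses a drift around the torus, so it leaves open the question of mixing pseudo-rotations of the disc (see \cite{FKr}).

\subsection{Strategy}

Put $e(t)=e^{2\pi i t}$. For an area-preserving $g$ and $u,v\in L^2(\T^2)$, the \emph{spectral measure} $\sigma^g_{u,v}$ is the complex measure on $\T$ defined by
$$\int e(t\xi)\,d\sigma^g_{u,v}(\xi)=\langle u\circ g^t,v\rangle,\qquad t\in\Z .$$
Measures are given the total variation norm. We will use that $\sigma^g_{u,v}$ is sesquilinear in $(u,v)$ and satisfies
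\begin{equation}\label{e.cs}
\|\sigma^g_{u,v}\|\le\|u\|_2\|v\|_2 .
\end{equation}
In particular, the functions $u$ for which $\sigma^g_{u,u}$ is absolutely continuous form a closed subspace. What we prove is the following.

\begin{thm}\label{T.main}
Fix \emph{(A)} or \emph{(B)}. Every $C^\infty$ neighborhood of a translation contains a minimal area-preserving $C^\infty$ diffeomorphism $f$ with that property, such that:
\begin{enumerate}
\item $\sigma^f_{\gamma,\gamma}$ is absolutely continuous for every non-trivial character $\gamma$ of $\T^2$;
\item there are functions $v_{n,1},\dots,v_{n,n}\in L^2_0$, $n\geq1$, with
$$\sum_{i,j=1}^n\big\|\sigma^f_{v_{n,i},v_{n,j}}-\delta_{ij}\Leb\big\|\longrightarrow0\quad\text{as } n\to\infty .$$
\end{enumerate}
\end{thm}

This implies the Theorem. By (1), $L^2_0$ is a direct integral $\int_\T^\oplus E_\xi\,d\xi$ on which $u\mapsto u\circ f$ acts as multiplication by $e(\xi)$, and $\sigma^f_{u,v}$ has density $\langle u(\xi),v(\xi)\rangle$. By (2), the Gram matrix of $v_{n,1}(\xi),\dots,v_{n,n}(\xi)$ is invertible outside a set whose measure tends to zero. So $\dim E_\xi=\infty$ almost everywhere, which is countable Lebesgue spectrum. Almost orthogonal cyclic subspaces are used to the same end in \cite{FFK}.

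\smallskip

The map $f$ is a limit of conjugates of shears $(x,y)\mapsto(x+\alpha,y+\phi(x))$ with $\alpha$ rational. A shear already has absolutely continuous spectrum on the functions of zero vertical average supported where $\phi'\ne0$, but it is not ergodic. A slow horizontal drift breaks its invariant circles. By itself, the drift would undo the shearing after each turn, and the correlations would come back. We prevent this by giving $\phi$ a thin plateau, in which the drifting orbits are delayed by an amount depending on the orbit. The new map is conjugate to a shear again, so the step can be repeated. The main point is that the step changes the spectral measures very little \emph{in total variation}.

The general scheme is that of Anosov and Katok \cite{AK}. As far as we know, running it on shears instead of translations is the idea behind Avila's example. We claim no novelty for that idea, nor for the existence of minimal maps with property (B). Obtaining mixing from stretching goes back to \cite{Ko75,Fa}. The proof below does not rely on any of these constructions.

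\section{Spectral results}

We regard $1$-periodic functions and subsets of $\R$ as defined on $\T$. An \emph{$\eps$-shear} is a map
$$T(x,y)=(x+\alpha,\ y+\phi(x))$$
of $\T^2$, together with an integer $q\geq1$ and non-degenerate compact intervals $J,K\subset\R$, such that:
\begin{itemize}
\item $q\alpha\in\Z$, and $\phi:\R\to\R$ is smooth and $1/q$-periodic, with rational mean $\bar\phi$;
\item on $K$ the function $\phi$ equals a rational constant $a\neq\bar\phi$;
\item on $J$ neither $\phi'$ nor $\phi-a$ vanishes, and $q|J|\geq1-\eps$.
\end{itemize}
The sets $\cJ=J+\frac1q\Z$ and $\cK=K+\frac1q\Z$ are disjoint, and their components alternate. We call $\cK\times\T$ the \emph{plateau} of $T$.

Let $Pu(x)=\int u(x,y)\,dy$. Denote by $\cH_T$ the space of $u\in L^2(\T^2)$ which vanish outside $\cJ\times\T$ and satisfy $Pu=0$, and by $d_T(u)$ the $L^2$ distance from $u$ to $\cH_T$. Comparing $u$ with $\one_\cJ(u-Pu)$ gives
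\begin{equation}\label{e.dist}
d_T(u)\le\|\one_\cJ Pu\|_2+\sqrt\eps\,\sup|u| .
\end{equation}
We call a function \emph{elementary of degree $B$} if it has the form
$$u^*(x,y)=\sum_{0<|b|\le B}u_b(x)\,e(by),$$
with each $u_b$ smooth and compactly supported in the interior of $\cJ$. Elementary functions are dense in $\cH_T$, and two of them satisfy
\begin{equation}\label{e.corr}
\langle u^*\circ T^t,v^*\rangle=\sum_b\int u_b(x+t\alpha)\,\overline{v_b(x)}\,e(tb\phi(x))\,dx .
\end{equation}

\begin{lemma}\label{l.shear}
Let $T$ be an $\eps$-shear.
\begin{enumerate}
\item If $u\in\cH_T$, then $\sigma^T_{u,u}$ is absolutely continuous.
\item The functions $e_b(x,y)=e(by)$ satisfy $\|\sigma^T_{e_b,e_{b'}}-\delta_{bb'}\Leb\|\le3\eps$ for all large enough positive integers $b,b'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\phi'\ne0$ on $\cJ$, two integrations by parts show that \eqref{e.corr} is $O(t^{-2})$. This gives (1) for elementary functions, and hence on $\cH_T$.

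We have $e_b\circ T^t=e(tb\phi(x))\,e_b$. So $\sigma^T_{e_b,e_{b'}}=0$ for $b\ne b'$, and $\sigma^T_{e_b,e_b}$ is the image of $dx$ under $x\mapsto b\phi(x)\bmod1$. The image of $dx|_\cJ$ under $\phi$ has a density $p\in L^1(\R)$, and its image under $b\phi\bmod 1$ has density $\frac1b\sum_{k\in\Z}p(\frac{\xi+k}b)$. As $b\to\infty$ this converges in $L^1(\T)$ to the constant $\int p=\Leb(\cJ)$. Indeed, for continuous compactly supported $p$ these are Riemann sums, and the general case follows by approximation in $L^1$. As $\Leb(\cJ)\geq1-\eps$, we obtain (2).
\end{proof}

We now describe the perturbation. We refer to the following data, chosen in this order, as situation \textbf{(S)}.
\begin{itemize}
\item An $\eps$-shear $T$ and a number $\hat\eps$, with $0<\hat\eps\le\eps\le1/100$.
\item A smooth $1/q$-periodic function $\chi$ with values in $[0,1]$, supported in the interior of $\cK$, whose mean $\beta$ is rational and positive. Note that $\beta\le\eps$.
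\item An integer $M\geq1$, and an integer $\hat q\geq1$ with $\hat qa\in\Z$.
\item A smooth $1/\hat q$-periodic function $w$ of zero mean, with $-\frac12\le w\le M$. It equals $M$ on a non-degenerate compact interval $\hat K$. On a compact interval $\hat J$ with $\hat q|\hat J|\geq1-\hat\eps$, it is affine, non-constant, and zero at the midpoint.
\item A number $\eta=|\bar\phi-a|/(qN)$, where $N$ is a positive integer.
\end{itemize}
To obtain $w$, start with a small periodic function which is odd about the midpoint of $\hat J$, is affine and non-constant on $\hat J$, and vanishes on some interval. In that interval add a very narrow flat-topped bump of height $M$, and subtract a low bump with the same integral and disjoint support. Note that $|w|\le\frac12$ on $\hat J$. Below, $\eta\to0$ means that $N\to\infty$ with all the other data fixed, and implicit constants may depend on these data.

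Let $W$ be a primitive of $w$, which is $1/\hat q$-periodic. Fix $x_0\in K$ and put
$$V(x)=\frac1\eta\int_{x_0}^x(\phi-a).$$
Then $V(x+1/q)=V(x)\pm N$, and $V$ takes integer values on $\cK$. The map
$$\Psi_\eta(x,c)=\big(x,\ c+\chi(x)W(c)+V(x)\big)$$
is a diffeomorphism of $\T^2$, with Jacobian $1+\chi(x)w(c)\geq\frac12$. It commutes with the translation $R$ by $(\alpha,a)$. In the coordinates $(x,c)$ consider the vector field
$$Y=\frac1{1+\chi(x)w(c)}\,\partial_x .$$
Its flow $Y^s$ commutes with $R$ and preserves $(1+\chi w)\,dx\,dc$. Therefore
$$T_\eta=\Psi_\eta\circ R\circ Y^\eta\circ\Psi_\eta^{-1}$$
is an area-preserving diffeomorphism.

\begin{lemma}\label{l.step}
In situation \textbf{(S)}, $T_\eta\to T$ in the $C^\infty$ topology as $\eta\to0$. Moreover $T_\eta=h_\eta\circ\hat T_\eta\circ h_\eta^{-1}$, where $\hat T_\eta$ is an $\hat\eps$-shear and $h_\eta$ is a smooth diffeomorphism preserving $\Leb$.
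\end{lemma}

\begin{proof}
Let $X$ be the image of $Y$ under $\Psi_0(x,c)=(x,c+\chi(x)W(c))$. This vector field does not depend on $\eta$. Over the interior of $\cK$ we have $\Psi_\eta=\Psi_0$ and $\phi=a$. Outside the support of $\chi$ we have $X=Y=\partial_x$ and $\Psi_\eta(x,c)=(x,c+V(x))$. In both regions, and hence everywhere,
\begin{equation}\label{e.field}
(\Psi_\eta)_*(\eta Y)=(\phi(x)-a)\,\partial_y+\eta X .
\end{equation}
So $T_\eta$ is the time-one map of this field followed by $R$, and it converges to $T$.

Now define
$$I(c)=c+\beta W(c),\qquad \theta(x,c)=\frac{x+w(c)\int_0^x\chi}{1+\beta w(c)} .$$
We have $I(c+1/\hat q)=I(c)+1/\hat q$ and $\theta(x+1/q,c)=\theta(x,c)+1/q$, and $\theta$ is $1/\hat q$-periodic in $c$. The map $(x,c)\mapsto(I,\theta)$ is a diffeomorphism of $\T^2$ whose Jacobian has absolute value $1+\chi w$. Let $h_\eta$ be its inverse followed by $\Psi_\eta$. Then $h_\eta$ preserves $\Leb$. Since $Y\theta=1/(1+\beta w)$, the map $\hat T_\eta=h_\eta^{-1}T_\eta h_\eta$ is
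$$\hat T_\eta(I,\theta)=(I+a,\ \theta+\hat\phi(I)),\qquad \hat\phi(I(c))=\alpha+\frac\eta{1+\beta w(c)} .$$
We check that it is an $\hat\eps$-shear with integer $\hat q$ and intervals $I(\hat J)$, $I(\hat K)$. As $dI=(1+\beta w)\,dc$, the mean of $\hat\phi$ is the rational number $\alpha+\eta$. On $I(\hat K)$ its value is $\alpha+\eta/(1+\beta M)$, a different rational number. On $I(\hat J)$ it avoids this value and has non-zero derivative. Finally $|I(\hat J)|=|\hat J|$, because $w$ has zero mean on $\hat J$.
\end{proof}

The conjugacy $h_\eta$ reverses orientation, which causes no difficulty. The main result of this section is the following.

\begin{prop}\label{p.spec}
Fix $T,\hat\eps,\chi,M$ as in \textbf{(S)}, and a finite set $\cU$ of continuous functions of zero mean bounded by $1$. If $\hat q$ is large enough, then for any $w$ as in \textbf{(S)}, all small enough $\eta$, and all $u,v\in\cU$:
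\begin{enumerate}
\item $\big\|\sigma^{T_\eta}_{u,v}-\sigma^T_{u,v}\big\|\le2d_T(u)+2d_T(v)+8\sqrt{\hat\eps}$;
\item $d_{\hat T_\eta}(u\circ h_\eta)\le2\sqrt\eps$.
\end{enumerate}
\end{prop}

The proof rests on a comparison of the correlations of $T_\eta$ and $T$ over all times at once. Write $\hat\cJ=\hat J+\frac1{\hat q}\Z$.

\begin{lemma}\label{l.corr}
In situation \textbf{(S)}, let $u^*,v^*$ be elementary of degree $B<\hat q/2$. Let $\kappa$ be a smooth real $1/\hat q$-periodic function supported in the interior of $\hat\cJ$. There are functions $u_\eta,v_\eta$ such that, as $\eta\to0$,
$$\|u_\eta-\kappa(y-V(x))\,u^*\|_2\to0,\qquad\|v_\eta-\kappa(y-V(x))\,v^*\|_2\to0,$$
and
$$\sum_{t\in\Z}\Big|\langle u_\eta\circ T_\eta^t,v_\eta\rangle-\|\kappa\|_2^2\,\langle u^*\circ T^t,v^*\rangle\Big|\longrightarrow0 .$$
\end{lemma}

\begin{proof}
Since $\phi-a$ does not vanish on $\cJ$, we can define smooth $1$-periodic functions
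$$G_b(x)=\Big(\frac\eta{2\pi i b\,(\phi(x)-a)}\Big)^3u_b(x)\,e(bV(x)),$$
extended by zero outside $\cJ$. They satisfy $\sup|G_b|=O(\eta^3)$. As $V'=(\phi-a)/\eta$, their third derivatives have the form
$$G_b'''=u_{b,\eta}\,e(bV),$$
where $u_{b,\eta}$ is supported in the support of $u_b$, and $u_{b,\eta}=u_b+O(\eta)$ in every $C^k$ norm. Define $v_{b,\eta}$ in the same way, and put
$$u_\eta=\kappa(y-V(x))\sum_bu_{b,\eta}(x)e(by),\qquad v_\eta=\kappa(y-V(x))\sum_bv_{b,\eta}(x)e(by).$$
The first assertion is clear.

Over $\cJ$ we have $y=c+V(x)$, and area is $dx\,dc$. In the coordinates $(x,c)$ the function $u_\eta$ is $\kappa(c)\sum_be(bc)G_b'''(x)$. Put $s=t\eta$ and write $Y^s(x,c)=(x_s,c)$, with $x$ and $x_s$ lifted to $\R$. Then $T_\eta^t$ reads $(x,c)\mapsto(x_s+t\alpha,c+ta)$, and $\kappa(c+ta)=\kappa(c)$. So $\langle u_\eta\circ T_\eta^t,v_\eta\rangle$ is the sum of the terms
\begin{equation}\label{e.term}
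e(bta)\int_{J_0}\overline{v_{b',\eta}(x)e(b'V(x))}\int_\T\kappa(c)^2e((b-b')c)\,G_b'''(x_s+t\alpha)\,dc\,dx
\end{equation}
over $b$, $b'$ and the $q$ intervals $J_0=J+i/q$, $0\le i<q$.

Fix such a term and let $\tau(c)=\beta w(c)/q$. The time that $Y$ takes to go from $x\in J_0$ to $\xi\in J_0+m/q$, $m\in\Z$, is
$$\int_x^\xi\big(1+\chi\,w(c)\big)=\xi-x+m\tau(c).$$
Hence $x_s$ lies in $J_0+m/q$ if and only if $x+s-m\tau(c)$ does, and in that case the two are equal. It follows that
$$G_b'''(x_s+t\alpha)=\sum_{m\in\Z}G_{b,m,t}'''\big(x+s-m\tau(c)\big),$$
where $G_{b,m,t}=\one_{J_0+m/q}\cdot G_b(\cdot+t\alpha)$. These functions are smooth because $t\alpha\in\frac1q\Z$. We split \eqref{e.term} according to $m$.

\smallskip

\emph{The terms with $m\neq0$.} On each component of $\hat\cJ$ the function $\tau$ is affine with non-zero slope, and $\kappa$ vanishes near the endpoints. We integrate by parts three times in $c$, moving the derivatives from $G_{b,m,t}$ to $\kappa(c)^2e((b-b')c)$. This shows that the term is $O(\eta^3|m|^{-3})$, uniformly in $t$. Moreover it vanishes unless $|s-m\tau(c)-m/q|\le1/q$ for some $c\in\hat\cJ$. This forces $|t|\le3|m|/\eta$. The sum of the absolute values of these terms, over all $t\in\Z$ and all $m\ne0$, is therefore
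$$O\Big(\sum_{m\neq0}\frac{|m|}\eta\cdot\frac{\eta^3}{|m|^3}\Big)=O(\eta^2).$$

\emph{The term with $m=0$.} Here the argument $x+s$ does not depend on $c$. Since $\kappa^2$ is $1/\hat q$-periodic and $|b-b'|<\hat q$, the integral in $c$ vanishes unless $b=b'$. In that case the term equals
\begin{equation}\label{e.zero}
\|\kappa\|_2^2\int_{J_0\cap(J_0-s)}u_{b,\eta}(x+s+t\alpha)\,\overline{v_{b,\eta}(x)}\;e\big(tb\,\phi_s(x)\big)\,dx,
\end{equation}
where $\phi_s(x)=\int_0^1\phi(x+rs)\,dr$. Here we used $ta+V(x+s)-V(x)=t\phi_s(x)$. On the interval of integration we have $|\phi_s'|\geq\min_J|\phi'|>0$. The amplitude vanishes near the endpoints of this interval, and the derivatives of the amplitude and of $\phi_s$ are bounded uniformly in $t$ and $\eta$. Two integrations by parts show that \eqref{e.zero} is $O(t^{-2})$, uniformly in $\eta$.

For fixed $t$ we have $s\to0$ as $\eta\to0$. So, by \eqref{e.corr}, the sum of \eqref{e.zero} over $b$ and $J_0$ tends to $\|\kappa\|_2^2\langle u^*\circ T^t,v^*\rangle$. By dominated convergence this limit holds in $\ell^1(\Z)$, which proves the lemma.
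\end{proof}

\begin{proof}[Proof of Proposition \ref{p.spec}]
For each $u\in\cU$ choose an elementary function $u^*$ with
$$\|u^*\|_2\le1,\qquad\|u-u^*\|_2\le d_T(u)+\sqrt{\hat\eps}.$$
Let $B$ bound their degrees, and take $\hat q>2B$. Choose $\kappa$ as in Lemma \ref{l.corr}, with values in $[0,1]$ and equal to $1$ on a set of measure at least $1-2\hat\eps$. The function $(1-\kappa)^2$ is $1/\hat q$-periodic, while $|u^*|^2$ has only frequencies of size at most $2B$ in $y$. Hence
$$\|(1-\kappa(y-V(x)))\,u^*\|_2=\|1-\kappa\|_2\|u^*\|_2\le\sqrt{2\hat\eps},$$
and so $\|u-u_\eta\|_2\le d_T(u)+(1+\sqrt2)\sqrt{\hat\eps}+o(1)$.

The norm of a measure on $\T$ is at most the $\ell^1$ norm of its Fourier coefficients. By Lemma \ref{l.corr} and \eqref{e.cs} we get
\begin{align*}
\|\sigma^{T_\eta}_{u,v}-\sigma^{T_\eta}_{u_\eta,v_\eta}\|&\le d_T(u)+d_T(v)+2(1+\sqrt2)\sqrt{\hat\eps}+o(1),\\
\|\sigma^{T_\eta}_{u_\eta,v_\eta}-\sigma^T_{u^*,v^*}\|&\le1-\|\kappa\|_2^2+o(1)\le2\hat\eps+o(1),\\
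\|\sigma^T_{u^*,v^*}-\sigma^T_{u,v}\|&\le d_T(u)+d_T(v)+2\sqrt{\hat\eps}.
\end{align*}
Adding these inequalities gives (1).

For (2), fix $c\in\hat\cJ$ and put $k=1/(1+\beta w(c))$, so that $|k-1|\le\eps$. Changing variables from $\theta$ to $x$,
$$P(u\circ h_\eta)(I(c))=\int_\T u(\Psi_\eta(x,c))\,\frac{1+\chi(x)w(c)}{1+\beta w(c)}\,dx .$$
The weight is a probability density, equal to $k$ on $\cJ$. So the complement of $\cJ$ contributes at most $1-k\,\Leb(\cJ)\le2\eps$ in absolute value. On $\cJ$ we have, uniformly in $c$,
$$\int_\cJ u(x,c+V(x))\,dx\longrightarrow\int_{\cJ\times\T}u\,d\Leb .$$
Indeed, it suffices to check this for characters, and for $b\ne0$ one integration by parts gives $\int_\cJ e(jx+bV(x))\,dx=O(\eta)$. The limit has absolute value at most $\eps$, because $u$ has zero mean. Thus $|P(u\circ h_\eta)|\le4\eps$ on $I(\hat\cJ)$ for small $\eta$. By \eqref{e.dist} applied to $\hat T_\eta$, we conclude that $d_{\hat T_\eta}(u\circ h_\eta)\le4\eps+\sqrt{\hat\eps}\le2\sqrt\eps$.
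\end{proof}

To obtain minimality and to distinguish (A) from (B), we also need to know the invariant measures and rotation vectors of $T_\eta$.

\begin{prop}\label{p.meas}
In situation \textbf{(S)} the following hold.
\begin{enumerate}
\item If $\mu$ is a weak limit of $T_\eta$-invariant probabilities $\mu_\eta$ along a sequence $\eta\to0$, then $\mu\geq(1+\beta M)^{-1}\Leb|_{\cJ\times\T}$.
\item For a suitable lift of $T_\eta$, the point $\Psi_\eta(x,c)$ has rotation vector
$$(\alpha,a)+\frac{(\eta,\ \bar\phi-a)}{1+\beta w(c)},$$
and $\Leb$ has rotation vector $(\alpha+\eta,\bar\phi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $R^{q\hat q}$ is the identity, the measure $(\Psi_\eta^{-1})_*\mu_\eta$ is invariant under $Y^{q\hat q\eta}$. Along a subsequence these measures converge to some $\nu$, which is then invariant under the whole flow of $Y$. So $\nu$ is an average of the probabilities $\frac{1+\chi(x)w(c)}{1+\beta w(c)}\,dx$ on the circles $\T\times\{c\}$. As $\Psi_\eta$ preserves $x$, the measures $\mu$ and $\nu$ have the same projection to the first coordinate. On $\cJ$ this projection is therefore $k\,dx$, for a constant $k\geq(1+\beta M)^{-1}$.

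By Lemma \ref{l.step}, $\mu$ is $T$-invariant. The map $T^q$ rotates the vertical circle over $x$ by $q\phi(x)$, which is irrational for all but countably many $x\in\cJ$. Hence the conditional measures of $\mu$ over almost every $x\in\cJ$ are Lebesgue. This proves (1).

The orbit of the field \eqref{e.field} through $\Psi_\eta(x,c)$ is closed. It has period $(1+\beta w(c))/\eta$ and homology class $(1,(\bar\phi-a)/\eta)$. Since $R$ commutes with this flow, we obtain the first formula in (2). The second follows by integration, because under $\Leb$ the coordinate $c$ has distribution $(1+\beta w(c))\,dc$.
\end{proof}

\section{Proof of Theorem \ref{T.main}}

Fix a complete metric defining the $C^\infty$ topology on the group of smooth area-preserving diffeomorphisms homotopic to the identity. Let $(\gamma_k)_{k\geq1}$ enumerate the non-trivial characters of $\T^2$, and let $(U_k)_{k\geq1}$ be a base of non-empty open sets. Put $\eps_n=100^{-n}$.

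We construct by induction the following objects:
\begin{itemize}
\item an $\eps_n$-shear $T_n$, a smooth diffeomorphism $H_n$ preserving $\Leb$, and the map $f_n=H_nT_nH_n^{-1}$;
\item a closed ball $\cV_n$ centered at $f_n$, of positive radius at most $2^{-n}$;
\item a finite set $\cU_n$ of continuous functions of zero mean bounded by $1$.
\end{itemize}
Denote by $\Delta_n$ the rotation vector of $\Leb$ for $f_n$, minus the rotation vector of the points in the $H_n$-image of the plateau of $T_n$. It does not depend on the lift. If $L_n\in GL(2,\Z)$ is the action of $H_n$ on homology, then
$$\Delta_n=L_n(0,\bar\phi_n-a_n)\ne0,$$
where $\bar\phi_n$ and $a_n$ are the data of $T_n$. We require the following properties.

\begin{enumerate}
\item[(a)] $d_{T_n}(u\circ H_n)\le2\cdot10^{1-n}$ for every $u\in\cU_n$.
\item[(b)] $\cU_n$ contains $v_{n,1},\dots,v_{n,n}$ with $\|\sigma^{f_n}_{v_{n,i},v_{n,j}}-\delta_{ij}\Leb\|\le3\eps_n$.
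\item[(c)] $\cV_{n+1}\subset\cV_n$, $\ \cU_n\cup\{\gamma_n\}\subset\cU_{n+1}$, and $\|\sigma^{f_{n+1}}_{u,v}-\sigma^{f_n}_{u,v}\|\le10^{2-n}$ for all $u,v\in\cU_n$.
\item[(d)] Every invariant probability $\mu$ of every $g\in\cV_{n+1}$ satisfies $\mu(U_k)>0$ whenever $k\le n$ and $\Leb(U_k)>\eps_n$.
\item[(e)] In case (A), every such $\mu$ satisfies $|\int\gamma_k\,d\mu|<5\eps_n$ for $k\le n$.
\item[(f)] In case (B), the rotation set of every $g\in\cV_{n+1}$ is disjoint from $\frac1{n!}\Z^2$, and $|\Delta_{n+1}|\geq(1-2^{-n-1})|\Delta_n|$.
\end{enumerate}

To start, we choose an $\eps_1$-shear $T_1$ in the given neighborhood. It can be taken of the form $(x+\alpha,\ y+r+r'w(x))$. Here $(\alpha,r)$ is a rational vector close to the given translation, $w$ is as in \textbf{(S)} with $\hat\eps=\eps_1$ and $\hat q\alpha\in\Z$, and $r'$ is a small positive rational. Take $H_1=\mathrm{id}$ and $\cV_1$ inside the given neighborhood. Let $\cU_1$ consist of one function $e_b$ with $b$ large. Then (a) and (b) hold, by \eqref{e.dist} and Lemma \ref{l.shear}.

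\smallskip

Suppose that stage $n$ has been constructed. We place ourselves in situation \textbf{(S)} with $T=T_n$, $\eps=\eps_n$ and $\hat\eps=\eps_{n+1}$, and fix $\chi$. In case (A) we take $M=1$. In case (B) we take $M$ so large that
$$\frac{\beta M}{1+\beta M}>1-2^{-n-1}.$$
We choose $\hat q$ and $w$ according to Proposition \ref{p.spec}, applied to the functions $u\circ H_n$ with $u\in\cU_n\cup\{\gamma_n\}$. For small $\eta$ we set
$$T_{n+1}=\hat T_\eta,\qquad H_{n+1}=H_n\circ h_\eta,\qquad\text{so that}\qquad f_{n+1}=H_nT_\eta H_n^{-1}.$$
Let $\cU_{n+1}$ consist of $\cU_n$, of $\gamma_n$, and of the functions $v_{n+1,i}=e_{b_i}\circ H_{n+1}^{-1}$. Here $b_1<\dots<b_{n+1}$ are chosen after $\eta$, large enough for Lemma \ref{l.shear}(2) to apply to $T_{n+1}$. This gives (b) at stage $n+1$. We now check the other properties for all small enough $\eta$.

Property (a) at stage $n+1$ follows from Proposition \ref{p.spec}(2) for the functions in $\cU_n\cup\{\gamma_n\}$, and from \eqref{e.dist} for the $v_{n+1,i}$. By Proposition \ref{p.spec}(1) and (a) at stage $n$, the norm in (c) is at most $8\cdot10^{1-n}+8\cdot10^{-n-1}\le10^{2-n}$. By Lemma \ref{l.step}, $f_{n+1}$ lies in the interior of $\cV_n$.

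Next we prove (d), (e) and (f) for the map $g=f_{n+1}$. By Proposition \ref{p.meas}(1), any weak limit $\mu$ of invariant probabilities of $f_{n+1}$, as $\eta\to0$, satisfies
$$\mu\geq(1+\beta M)^{-1}\Leb|_E,\qquad E=H_n(\cJ\times\T),\qquad\Leb(E)\geq1-\eps_n .$$
So $\mu$ gives positive mass to every open set of area greater than $\eps_n$. Since giving zero mass to a fixed open set is a closed condition, (d) holds for small $\eta$. If $M=1$, then $\mu$ and $\Leb$ both dominate a measure of mass at least $1-2\eps_n$. Hence $\|\mu-\Leb\|\le4\eps_n$, and (e) holds for small $\eta$.

For (f), Proposition \ref{p.meas}(2) shows that the rotation vectors of a lift of $T_\eta$ have first coordinate in $(\alpha,\alpha+2\eta]$. For small $\eta$ this interval misses $\frac1{n!}\Z$. As $\frac1{n!}\Z^2$ is invariant under $L_n$ and under integer translations, the rotation set of $f_{n+1}$ is disjoint from it. The plateau of $T_{n+1}$ corresponds to $c\in\hat K+\frac1{\hat q}\Z$, where $w=M$. So the same proposition gives
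$$\Delta_{n+1}=\frac{\beta M}{1+\beta M}\,\big(\Delta_n+\eta L_n(1,0)\big),$$
and the inequality in (f) holds for small $\eta$.

We now fix $\eta$. If $g_j\to g$ uniformly, every weak limit of $g_j$-invariant probabilities is $g$-invariant. It follows that the conditions on $g$ in (d), (e) and (f) are open. So they hold on a small enough ball $\cV_{n+1}\subset\cV_n$ around $f_{n+1}$. This completes the induction.

\smallskip

The maps $f_n$ converge to an area-preserving $C^\infty$ diffeomorphism $f$, which belongs to every $\cV_n$. By (d), every $f$-invariant probability has full support. Since every non-empty compact invariant set carries such a measure, $f$ is minimal.

In case (A), property (e) shows that every invariant probability annihilates all the non-trivial characters. So $f$ is uniquely ergodic.

In case (B), property (f) shows that $\rho(F)$ contains no rational point. Being convex and compact, it is a point or a segment. Each $f_n$ has two invariant probabilities whose rotation vectors differ by $\Delta_n$. Passing to weak limits we obtain
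$$\operatorname{diam}\rho(F)\geq|\Delta_1|\prod_{n\geq1}(1-2^{-n-1})>0,$$
so $\rho(F)$ is a non-degenerate segment.

It remains to prove (1) and (2). Let $u,v\in\cU_n$. By (c), the measures $\sigma^{f_k}_{u,v}$ form a Cauchy sequence in total variation. Their Fourier coefficients converge to those of $\sigma^f_{u,v}$, so
\begin{equation}\label{e.lim}
\|\sigma^f_{u,v}-\sigma^{f_n}_{u,v}\|\le2\cdot10^{2-n},\qquad u,v\in\cU_n .
\end{equation}
A non-trivial character $\gamma$ belongs to $\cU_n$ for all large $n$. By (a), \eqref{e.cs} and Lemma \ref{l.shear}(1), the measure $\sigma^{f_n}_{\gamma,\gamma}$ is within $4\cdot10^{1-n}$ of an absolutely continuous measure. By \eqref{e.lim}, $\sigma^f_{\gamma,\gamma}$ is a limit in total variation of absolutely continuous measures, and this proves (1). Finally, (b) and \eqref{e.lim} give
$$\sum_{i,j=1}^n\big\|\sigma^f_{v_{n,i},v_{n,j}}-\delta_{ij}\Leb\big\|\le n^2\big(3\eps_n+2\cdot10^{2-n}\big)\longrightarrow0,$$
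which is (2). This proves Theorem \ref{T.main}, and with it the Theorem. \qed

\smallskip

The rotation vector of $\Leb$ for $f_n$ is rational, and the radius of $\cV_n$ may be chosen as small as we wish once $f_n$ is known. So in case (A) the rotation vector of $f$ can be approximated by rational vectors at any prescribed speed. In contrast with the disc \cite{Br,AFLXZ}, no Liouville condition of this kind forces a smooth area-preserving pseudo-rotation of the torus to be rigid.

\end{document}
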